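# All-Pairs Shortest Paths Below Stretch Two in Almost Quadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Almost-quadratic algorithms for approximate all-pairs shortest paths (APSP) with constant additive error have so far stopped at stretch 2. Gupta and Shandilya reached stretch 2 in $\tilde O(n^2)$ time for all pairs beyond a constant distance. We show that this barrier can be broken and that, under a standard hypothesis, combinatorial algorithms cannot break it.

For undirected unweighted graphs we compute, deterministically in $n^{2+o(1)}$ time, an estimate between $d$ and $\frac32d+\frac52$ for every pair at distance $d$. The algorithm extends to weighted graphs. In $\tilde O(n^2)$ time we obtain $(\frac53+\varepsilon)d+O_\varepsilon(1)$. Both algorithms use fast matrix multiplication.

Under the combinatorial clique hypothesis, no almost-quadratic combinatorial algorithm achieves $(2-\varepsilon)d+O(1)$. Under the same hypothesis, the $\tilde O(\min\{n^{3/2}m^{1/2},n^{7/3}\})$ algorithm of Dor, Halperin and Zwick for additive error 2 is optimal among combinatorial algorithms at every edge density.

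## 1. Introduction

Let $G$ be an undirected graph with $n$ vertices, $m$ edges and distance function $d$. Graphs are unweighted unless stated otherwise. An *$(\alpha,\beta)$-approximation* is a table $\delta$ with

$$d(s,t)\le\delta(s,t)\le\alpha\, d(s,t)+\beta\qquad\text{for all }s,t.$$

The output has $n^2$ entries, so the basic question is:

> For which constants $(\alpha,\beta)$ can an $(\alpha,\beta)$-approximation be computed in almost quadratic time?

The notation $\tilde O$ hides polylogarithmic factors. As is usual with matrix multiplication, time $n^{2+o(1)}$ means $O(n^{2+\eta})$ for every fixed $\eta>0$. The constants $\alpha$ and $\beta$ may not depend on $\eta$.

### 1.1 Previous results

**Stretch 2.** A $(2,1)$-approximation can be computed combinatorially in $\tilde O(n^2)$ time [BeK07, BK10, Knu17]. In weighted graphs the corresponding guarantee is $2d+W$, where $W$ is the largest edge weight on a shortest path [BeK07, BK10].

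In $\tilde O(n^2)$ time, the additive term has been removed for pairs at distance $\Omega(\log n)$ [DHZ00], then $\Omega(\log\log n)$ [Gup25], and then at least 906 [GS26]. The last result uses matrix multiplication.

OpenAI's bound $\omega\le9/4$ [Ope26] led to the rectangular bound $\omega(1,\frac12,1)=2$ [Uzn26, ABZ26]. As Saggi and Sapir observe [SS26], the algorithms of [DFK+24, SY24] therefore now give a $(2,0)$-approximation in $n^{2+o(1)}$ time.

**Stretch below 2.** Dor, Halperin and Zwick [DHZ00] gave combinatorial algorithms with the following bounds:

- additive error 2 in time $\tilde O(\min\{n^{3/2}m^{1/2},n^{7/3}\})$;
- additive error $2c$, for $c\ge2$, in time $\tilde O(n^{2+1/(3c-1)})$.

Matrix multiplication improves these exponents [DKR+22, SY24, JKSV25], but they remain above 2. Near-additive spanners give a $(1+\varepsilon,\beta)$-approximation in $O(n^{2+\eta})$ time, but $\beta\to\infty$ as $\eta\to0$ [Elk05]. To our knowledge, no almost-quadratic algorithm was known for any constants $\alpha<2$ and $\beta$.

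**Lower bounds.** Distinguishing distance 2 from distance 4 is as hard as Boolean matrix multiplication [ACIM99, DHZ00]. This covers only $2\alpha+\beta<4$. To our knowledge, no superquadratic conditional lower bound was known for any $\beta\ge2$, even for combinatorial algorithms.

### 1.2 New results

**Theorem 1.**

(a) A $(\frac32,\frac52)$-approximation can be computed deterministically in $n^{2+o(1)}$ time.

(b) Fix $\varepsilon>0$, and let $G$ have positive integer weights bounded by a polynomial in $n$. In $n^{2+o(1)}$ time one can compute, with high probability, estimates satisfying

$$d(s,t)\le\delta(s,t)\le\left(\tfrac32+\varepsilon\right)d(s,t)+\tfrac52W_{st}.$$

Here $W_{st}$ is the largest edge weight on any chosen shortest $s$–$t$ path.

The second theorem has only polylogarithmic overhead and does not use the 2026 matrix multiplication bounds.

**Theorem 2.** For every $\varepsilon>0$ there is a constant $\beta$ such that a $(\frac53+\varepsilon,\beta)$-approximation can be computed with high probability in $\tilde O(n^2)$ time.

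In particular, the stretch 2 in the theorem of Gupta and Shandilya can be replaced by $1.67$, with a different constant distance threshold.

For the lower bounds, let $\mathrm{Gap}_k$ be the problem of outputting one bit for every pair of vertices. The bit must be 1 if the distance is exactly $2k$, and 0 if the distance is at least $4k$.

**Theorem 3.** Fix an integer $k\ge1$ and reals $0<\varepsilon\le\kappa\le1/(2^k-1)$. Suppose $\mathrm{Gap}_k$ can be solved in time $O(n^{2+\kappa-\varepsilon})$ on graphs with at most $n^{1+2^{k-1}\kappa}$ edges. Then a $(2k+1)$-clique in an $N$-vertex graph can be detected in time $\tilde O(N^{2k+1-\varepsilon})$. The reduction is combinatorial.

The *combinatorial clique hypothesis* says that, for fixed $h\ge3$ and $\varepsilon>0$, no combinatorial algorithm detects $h$-cliques in $O(N^{h-\varepsilon})$ time [ABV15, LVW18]. As usual, "combinatorial" informally excludes fast matrix multiplication. The running-time implication in Theorem 3 is unconditional and does not depend on this notion.

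**Corollary 4.** Under the combinatorial clique hypothesis, the following hold for combinatorial algorithms.

(a) For every fixed $1<\mu\le2$, additive error 2 on graphs with at most $m=n^\mu$ edges requires time $\min\{n^{3/2}m^{1/2},n^{7/3}\}/n^{o(1)}$. This matches [DHZ00], and it needs the hypothesis only for 5-cliques.

(b) For every fixed integer $c\ge 0$, additive error $2c+1$ requires time $n^{2+1/(2^{c+1}-1)-o(1)}$.

(c) For constants $\alpha,\beta\ge1$, an $(\alpha,\beta)$-approximation can be computed in $n^{2+o(1)}$ time if and only if $\alpha\ge2$. The lower bound holds even if the guarantee is required only for pairs beyond a constant distance.

(d) The guarantee of Theorem 1(a) requires time $n^{15/7-o(1)}$.

So, with constant additive error in almost quadratic time, the best combinatorial stretch is conditionally exactly 2, while the best stretch in general is at most $3/2$.

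### 1.3 Ideas and their origins

Gupta and Shandilya split a shortest path into two low-degree ends and a middle, and use matrix multiplication when the middle has a large neighbourhood. We keep this picture, but they force the middle to have constant length, while we let it be half the path.

A trimming lemma (Section 3) removes length about $\rho$ from *both* ends while paying for only *one* detour, of length about $2\rho$. For the remaining middle there are two cases. If its midpoint has a small ball, its length is found exactly by enumerating pairs within balls. Otherwise the midpoint is near one of $\tilde O(\sqrt n)$ hubs, and we route the whole path through that hub. The trimming error and the hub error are never paid together.

The pivot hierarchy and the Dijkstra searches with shortcuts come from [DHZ00, CZ01, TZ05, BK10]. Tabulating pairs whose balls meet is used in [PR10]. Routing through hubs by rectangular matrix multiplication is used in [DFK+24, SY24, GS26].

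The lower bound uses layered graphs whose nodes are partial cliques, as in [LVW18, DJVW22]. The obstacle is that a walk can bypass the test performed by any one layer of edges, by crossing it three times. We therefore encode the same clique problem $k$ times, in nested pairs of edge layers. Each encoding certifies a clique by itself, and a walk shorter than $4k$ leaves at least one encoding intact.

## 2. Tools

In Sections 3–5 we assume that $G$ is simple and connected and that $n\ge2$. Components can be treated separately. A *table* is a symmetric matrix $\delta\ge d$, with infinite entries allowed. We use the following known results.

- **(T1) Hitting sets.** Given at most $n$ subsets of $V$, each of size $b$, the greedy algorithm finds a set of size $O((n/b)\log n)$ meeting all of them, in $\tilde O(nb)$ time [ACIM99].
- **(T2) Long distances.** For an absolute constant $C$, a table with additive error at most $C\log n$ can be computed deterministically in $\tilde O(n^2)$ time [DHZ00].
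- **(T3) Rectangular products.** Matrix products of shapes $n\times\sqrt n\times n$ and $\sqrt n\times n\times n$ take $n^{2+o(1)}$ time [Uzn26, ABZ26]. Boolean products of shape $n\times n^{0.1}\times n$ take $\tilde O(n^2)$ time [Cop82, Wil14].
- **(T4) Weighted graphs.** Fix $\varepsilon>0$ and assume polynomially bounded integer weights. Given (T3), $(1+\varepsilon)$-approximate distances from $\tilde O(\sqrt n)$ sources can be computed with high probability in $n^{2+o(1)}$ time [EN22]. So can a $(1+\varepsilon)$-approximate min-plus product of shape $n\times\tilde O(\sqrt n)\times n$ [Zwi02].
- **(T5) Spanners.** A subgraph with $O(n^{4/3})$ edges that preserves distances up to an additive constant can be found in $O(n^2)$ time [Knu17]. For fixed $\varepsilon,\zeta,\eta>0$, a subgraph $H$ with $O(n^{1+\zeta})$ edges and $d_H\le(1+\varepsilon)d+O(1)$ can be found in $O(mn^\eta)$ time [Elk05].

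For a nonempty set $A\subseteq V$ of *hubs*, define

$$\delta_A(s,t)=\min_{a\in A}\big(d(s,a)+d(a,t)\big).$$

If $v$ lies on a shortest $s$–$t$ path, the triangle inequality gives

$$\delta_A(s,t)\le d(s,t)+2\,d(v,A).\tag{1}$$

## 3. The trimming lemma

This section allows arbitrary positive edge weights.

**Lemma 5.** Given a table $\delta_0$, one can compute deterministically in $\tilde O(n^2)$ time a table $\delta_1$ with the following property. Let $P$ be a shortest path between distinct vertices $s$ and $t$, let $W$ be its largest edge weight, and let $\rho\ge0$ be any real number. Then at least one of the following holds.

(i) $\delta_1(s,t)\le d(s,t)+2\rho$.

(ii) There are vertices $x,y$ on $P$, in the order $s,x,y,t$, such that $d(s,x)>\rho-W$, $\ d(y,t)>\rho-W$, and

$$\delta_1(s,t)\le d(s,x)+\delta_0(x,y)+d(y,t)+2\rho+2W.$$

The algorithm does not depend on $\rho$.

**Proof.**

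*The hierarchy.* Let $L=\lceil\log_2n\rceil$, $A_0=V$ and $A_L=\emptyset$. For $0<i<L$, use (T1) to find a set $A_i$ of size $\tilde O(n/2^i)$ with this property: for every vertex of degree at least $2^i$, the set $A_i$ contains the other endpoint of one of its $2^i$ lightest edges. The same property holds vacuously for $A_L$.

Let $r_i(v)=d(v,A_i)$, and let $p_i(v)$ be a vertex of $A_i$ nearest to $v$. If $A_i$ is empty, then $r_i=\infty$ and all operations involving $p_i$ are omitted. One Dijkstra search per level computes these values. Put

$$E_i=\{uv\in E:\ w(uv)<\max(r_i(u),r_i(v))\}.$$

Each vertex $v$ has fewer than $2^i$ incident edges lighter than $r_i(v)$, so $|E_i|\le n2^i$. By definition,

$$uv\in E\setminus E_i\quad\Longrightarrow\quad r_i(u),\,r_i(v)\le w(uv).\tag{2}$$

*The algorithm.* For each $i=0,\dots,L-1$, form a graph $H_i$ on $V$. It contains the edges $E_{i+1}$. For every $v$ and $j\in\{i,i+1\}$, it also contains an edge between $v$ and $p_j(v)$ of weight $r_j(v)$. Thus $H_i$ has $O(n2^i)$ edges and $d_{H_i}\ge d$.

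Compute the following, where an empty minimum is $\infty$.

1. For $q\in A_{i+1}$ and $x\in V$:
$$f(q,x)=\min\{r_{i+1}(y)+\delta_0(y,x):\ p_{i+1}(y)=q\}.$$
2. For $q\in A_{i+1}$ and $v\in V$:
$$g(q,v)=\min_{x\in V}\big(f(q,x)+d_{H_i}(x,v)\big).$$
3. For $p\in A_i$ and $v\in V$:
$$h(p,v)=\min\Big\{d_{H_i}(p,v),\ \min_{q\in A_{i+1}}\big(g(q,p)+d_{H_i}(q,v)\big)\Big\}.$$
4. For all $s,t$, offer $r_i(s)+h(p_i(s),t)$ as a candidate for both $\delta_1(s,t)$ and $\delta_1(t,s)$.

Each entry of $\delta_1$ is its smallest candidate over all $i$. By the triangle inequality, $f$, $g$, $h$ and $\delta_1$ never underestimate distances.

*Running time.* Steps 1 and 4 take $O(n^2)$ time. Step 2 is one Dijkstra search in $H_i$ for each $q$, started with the labels $f(q,\cdot)$. Step 3 is likewise one search for each $p$. So a level costs $(|A_i|+|A_{i+1}|)\cdot\tilde O(n2^i)+O(n^2)=\tilde O(n^2)$, and there are $O(\log n)$ levels.

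*The guarantee.* Let $i$ be the largest index with $\min(r_i(s),r_i(t))\le\rho$. It exists because $r_0=0$, and $i<L$ because $r_L=\infty$. The conclusion is symmetric in $s$ and $t$, so assume $r_i(s)\le\rho$. Put $p=p_i(s)$. By the maximality of $i$,

$$r_{i+1}(s)>\rho\qquad\text{and}\qquad r_{i+1}(t)>\rho.\tag{3}$$

If every edge of $P$ is in $E_{i+1}$, then $h(p,t)\le\rho+d(s,t)$, and Step 4 gives (i).

Otherwise, orient $P$ from $s$ to $t$. Let $x$ be the start of the first edge outside $E_{i+1}$, and let $y$ be the end of the last such edge. The subpaths $P[s,x]$ and $P[y,t]$ lie in $H_i$. By (2), both $r_{i+1}(x)$ and $r_{i+1}(y)$ are at most $W$. By (3),

$$\rho<r_{i+1}(s)\le d(s,x)+W,\qquad \rho<r_{i+1}(t)\le d(y,t)+W.$$

Let $q=p_{i+1}(y)$. The four steps give, in turn,

$$\begin{aligned}
f(q,x)&\le W+\delta_0(x,y),\\
g(q,p)&\le f(q,x)+d(x,s)+\rho,\\
h(p,t)&\le g(q,p)+W+d(y,t),\\
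\delta_1(s,t)&\le\rho+h(p,t).
\end{aligned}$$

Combining these inequalities proves (ii). ∎

## 4. Stretch 3/2: proof of Theorem 1

### 4.1 Balls and hubs

Let $b=\lceil\sqrt n\rceil$. For every vertex $v$, compute a set $B(v)$ of $b$ vertices nearest to $v$, including $v$ itself, together with their exact distances from $v$.

This takes $\tilde O(n^2)$ time in total. Sort the adjacency lists once, and stop Dijkstra's algorithm from $v$ after it settles $b$ vertices. While fewer than $b$ vertices are settled, a lightest edge from a settled vertex to an unsettled one can be chosen among that vertex's $b$ lightest edges. So each search needs to scan only $b^2=O(n)$ edges.

By (T1), find a hub set $A$ of size $\tilde O(\sqrt n)$ that meets every $B(v)$. Then

$$d(v,u)<d(v,A)\quad\Longrightarrow\quad u\in B(v).\tag{4}$$

Enumerate all pairs within each $B(v)$. In $O(nb^2)=O(n^2)$ time this gives the table

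$$\delta_0(x,y)=\min\{d(x,v)+d(v,y):\ v\in V,\ x,y\in B(v)\}.$$

Apply Lemma 5 to $\delta_0$ to obtain $\delta_1$.

**Lemma 6.** Let $P$ be a shortest path between distinct vertices $s,t$, with length $D$ and largest edge weight $W$. Then

$$\min\{\delta_1(s,t),\ \delta_A(s,t)\}\le\frac{3D+5W}{2}.$$

**Proof.** Use Lemma 5 with $\rho=(D+W)/4$. In case (i), $\delta_1(s,t)\le(3D+W)/2$.

In case (ii), let $\ell=d(x,y)$. Then

$$\ell<D-2\rho+2W=\frac{D+3W}{2}.$$

Some vertex $v$ of $P[x,y]$ is within $W/2$ of the midpoint of that subpath. So $d(v,x)$ and $d(v,y)$ are both at most $R:=(\ell+W)/2$.

If $d(v,A)\le R$, then (1) gives

$$\delta_A(s,t)\le D+\ell+W\le\frac{3D+5W}{2}.$$

If $d(v,A)>R$, then $x,y\in B(v)$ by (4). Hence $\delta_0(x,y)=\ell$, and (ii) gives

$$\delta_1(s,t)\le D+2\rho+2W=\frac{3D+5W}{2}.\qquad∎$$

It remains to compute $\delta_A$ accurately enough.

### 4.2 Unweighted graphs

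Let $\Lambda=\lceil4C\log n\rceil+3$, with $C$ from (T2). For $0\le j\le\Lambda$, let $M_j$ be the Boolean $A\times V$ matrix with $M_j[a,v]=1$ exactly when $d(a,v)\le j$.

The matrix $M_{j+1}$ is the Boolean product of $M_j$ with the adjacency matrix of $G$, after setting the diagonal of the latter to 1. Whenever $\delta_A(s,t)\le\Lambda$, we have

$$\delta_A(s,t)=\min\{j+j':\ 0\le j,j'\le\Lambda,\ (M_j^{\mathsf T}M_{j'})[s,t]=1\}.\tag{5}$$

In all cases the right-hand side is at least $d(s,t)$. The computation uses $O(\log^2n)$ products of shapes $|A|\times n\times n$ and $n\times|A|\times n$. By (T3) it takes $n^{2+o(1)}$ time.

Output the entrywise minimum of $\delta_1$, the right-hand side of (5), and the table of (T2), with zeros on the diagonal. Consider a pair at distance $D\ge1$.

- If $D\ge2C\log n$, then (T2) gives an estimate of at most $3D/2$.
- Otherwise $(3D+5)/2\le\Lambda$, so Lemma 6 and (5) give an estimate of at most $(3D+5)/2$.

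Every step is deterministic. This proves Theorem 1(a).

### 4.3 Weighted graphs

Apply the two parts of (T4) in succession, each with a sufficiently small constant error. In $n^{2+o(1)}$ time this gives a table between $\delta_A$ and $(1+\varepsilon/4)\delta_A$. Output its entrywise minimum with $\delta_1$. By Lemma 6 and $W\le D$, the estimate is at most

$$\Big(1+\frac\varepsilon4\Big)\frac{3D+5W}{2}\le\Big(\frac32+\varepsilon\Big)D+\frac52W.$$

This proves Theorem 1(b). ∎

## 5. Polylogarithmic overhead: proof of Theorem 2

Apply the two constructions of (T5) in succession, the second with $\zeta=0.05$ and $\eta=1/2$. In $O(n^2)$ time we obtain a connected spanning subgraph $H$ with $m'=O(n^{1.05})$ edges and

$$d_G\le d_H\le(1+3\varepsilon/5)\,d_G+O_\varepsilon(1).$$

It therefore suffices to compute a $(\frac53,\frac83)$-approximation for $H$. For the rest of this section, distances and degrees refer to $H$.

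**Balls.** From each vertex $v$, run breadth-first search, and stop as soon as the processed vertices have total degree at least $n$. This must happen, since the sum of all degrees is at least $2(n-1)\ge n$. Let $B(v)$ be the set of processed vertices. Its total degree is less than $2n$, so all the searches together take $O(n^2)$ time.

**Hubs.** Draw $\Theta((m'/n)\log n)$ vertices independently, each with probability proportional to its degree, and call the resulting set $A$. A single draw lands in $B(v)$ with probability at least $n/(2m')$. So with high probability $A$ meets every $B(v)$. Since $B(v)$ is an initial segment of a breadth-first order, (4) holds again.

**Trimming.** Set $\delta_0(x,y)=d(x,y)$ if $y\in B(x)$ or $x\in B(y)$, and $\delta_0(x,y)=\infty$ otherwise. Let $\delta_1$ be the table of Lemma 5.

Consider a pair $s,t$ at distance $D\ge1$, and use the lemma with the integer $\rho=\lceil(D-1)/3\rceil$. In case (i) the error is at most $2\rho$. In case (ii), integrality gives $d(s,x)\ge\rho$ and $d(y,t)\ge\rho$. Hence

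$$d(x,y)\le D-2\rho\le\rho+1.$$

If $d(x,A)\le\rho+1$, then $\delta_A(s,t)\le D+2\rho+2$ by (1). Otherwise $y\in B(x)$ by (4), so $\delta_0(x,y)$ is exact and $\delta_1(s,t)\le D+2\rho+2$. Since $\rho\le(D+1)/3$, in every case

$$\min\{\delta_1(s,t),\delta_A(s,t)\}\le\frac{5D+8}{3}.$$

**Hub distances.** We finish as in Section 4.2. Now $|A|=\tilde O(n^{0.05})$, so breadth-first searches from the hubs give the matrices $M_j$ in $\tilde O(n^{1.1})$ time. The products in (5) take $\tilde O(n^2)$ time by the second part of (T3). Pairs with $D\ge2C\log n$ are handled by (T2). For all other pairs $(5D+8)/3\le\Lambda$, so (5) suffices. ∎

## 6. Lower bounds

### 6.1 The construction

Let $\Gamma$ be a $(2k+1)$-partite graph with parts

$$Z,\quad X_1,\dots,X_k,\quad Y_1,\dots,Y_k.$$

A *full clique* is a clique with one vertex in every part. Define the following collections of parts:

$$\mathcal C_0=\emptyset,\qquad \mathcal C_j=\{Z\}\cup\{X_i,Y_i:\ i<j\}\quad(1\le j\le k),$$

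$$\mathcal L_j=\mathcal C_j\cup\{X_i:\ i>j\},\qquad \mathcal R_j=\mathcal C_j\cup\{Y_i:\ i>j\}\quad(0\le j\le k).$$

Note that $\mathcal L_k=\mathcal R_k$. We build an undirected graph $G$ with $2k+1$ layers, in the order

$$L_0,\ L_1,\ \dots,\ L_k=R_k,\ \dots,\ R_1,\ R_0.$$

A node of $L_j$ is a choice of one vertex of $\Gamma$ from each part in $\mathcal L_j$. Nodes of $R_j$ are defined in the same way from $\mathcal R_j$.

Two nodes in consecutive layers are adjacent if they agree on their common parts and their union is a clique of $\Gamma$. There are no other edges. Call a pair $(s,t)\in L_0\times R_0$ *admissible* if $s\cup t$ is a clique of $\Gamma$.

For $k=1$ this is the classical reduction from triangle detection. For $k=2$ the layers have the form

$$(x_1,x_2)\ -\ (z,x_2)\ -\ (z,x_1,y_1)\ -\ (z,y_2)\ -\ (y_1,y_2).$$

The middle node chooses $x_1$ and $y_1$ afresh, and they need not agree with the choices at the endpoints. For an admissible pair, the two outer edges certify a 5-clique by themselves, and so do the two inner edges.

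**Lemma 7.** If $\Gamma$ has a full clique, then some admissible pair is at distance exactly $2k$. Otherwise every admissible pair is at distance at least $4k$.

**Proof.** Restricting a full clique to the parts of each layer gives a path of length $2k$ between an admissible pair. No path from $L_0$ to $R_0$ is shorter.

Conversely, suppose an admissible pair $(s,t)$ is joined by a walk of length less than $4k$. We find a full clique.

For each $j\in\{1,\dots,k\}$, the walk uses an odd number $a_j$ of edges between $L_{j-1}$ and $L_j$. It also uses an odd number $b_j$ of edges between $R_j$ and $R_{j-1}$. Hence $a_j+b_j$ is either 2 or at least 4. Since $\sum_j(a_j+b_j)<4k$, there is an index $j$ with $a_j=b_j=1$.

Let $e$ and $e'$ be the two corresponding edges. Removing them splits the walk into three pieces.

- The first piece stays in $L_0,\dots,L_{j-1}$. All these layers contain the parts $X_j,\dots,X_k$. Adjacent nodes agree on common parts, so the choices in these parts remain those of $s$. Call this set of vertices $S$.
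- The second piece stays in $L_j,\dots,L_k=R_k,\dots,R_j$. All these layers contain the parts of $\mathcal C_j$, so the choices in those parts are constant. Call this set $Q$.
- The third piece stays in $R_{j-1},\dots,R_0$. Its choices in $Y_j,\dots,Y_k$ are those of $t$. Call this set $T$.

The edge $e$ shows that $S\cup Q$ is a clique. The edge $e'$ shows that $Q\cup T$ is a clique. Admissibility shows that $S\cup T$ is a clique. So $S\cup Q\cup T$ is a clique, and it has one vertex in every part. ∎

### 6.2 Proof of Theorem 3

Given an $N$-vertex graph, take $2k+1$ copies of its vertex set. Join two vertices in different copies when their originals are adjacent. The given graph has a $(2k+1)$-clique exactly when this multipartite graph has a full clique.

**Splitting into instances.** Let $K=\lfloor N^\kappa\rfloor$, so that $K^{2^k-1}\le N$. We use the part sizes

$$|Z|=K,\qquad |X_i|=|Y_i|=K^{2^{i-1}}\quad(i<k),\qquad |X_k|=|Y_k|=\big\lfloor N/K^{2^{k-1}-1}\big\rfloor.$$

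All of them lie between 1 and $N$. Put $n_0=\prod_i|X_i|$. Then $N/2\le n_0\le N$, and the product of all the part sizes is $Kn_0^2=\Theta(N^{2+\kappa})$.

Partition each of the $2k+1$ copies into blocks of the corresponding size, padding the last block with isolated vertices. Choosing one block from each copy gives an instance $\Gamma$. There are $O(N^{2k+1}/N^{2+\kappa})$ instances, and every full clique lies in one of them.

**Number of nodes.** Fix an instance and build $G$. For $j\ge1$, the number of choices on the parts of $\mathcal C_j$ is

$$K\prod_{i<j}K^{2^i}=K^{2^j-1},$$

and the value $K^{2^j-1}$ is also correct for $j=0$. For $j<k$ this equals $\prod_{i\le j}|X_i|$, so $|L_j|=|R_j|=n_0$. The middle layer has $K^{2^k-1}\le N$ nodes. After adding isolated nodes, we may assume that $G$ has exactly $n=(2k+1)N$ nodes.

**Number of edges.** A neighbour in $L_j$ of a given node of $L_{j-1}$ is determined by its choices on $\mathcal C_j\setminus\mathcal C_{j-1}$. There are $K^{2^{j-1}}$ such choices, and the same holds on the right side. So the number of edges is at most

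$$2kN\cdot K^{2^{k-1}}\le n^{1+2^{k-1}\kappa}.$$

**Running time.** Since $k$ is constant, testing all pairs of nodes builds $G$ and lists the admissible pairs in $O(N^2)$ time. Run the assumed algorithm for $\mathrm{Gap}_k$. By Lemma 7, it outputs 1 on some admissible pair exactly when $\Gamma$ has a full clique.

Because $\varepsilon\le\kappa$, each instance costs $O(N^{2+\kappa-\varepsilon})$. The total is $O(N^{2k+1-\varepsilon})$. If the algorithm is randomized, repeat it $O(\log N)$ times per instance and take the majority decision. ∎

### 6.3 Proof of Corollary 4

An $(\alpha,\beta)$-approximation solves $\mathrm{Gap}_k$ whenever $2k\alpha+\beta<4k$: output 1 exactly when the estimate is below $4k$. Each part follows from Theorem 3 with the parameters below.

(a) Take $k=2$ and $\kappa=\min\{(\mu-1)/2,\ 1/3\}$. Then $n^{1+2\kappa}\le m$ and $n^{2+\kappa}=\min\{n^{3/2}m^{1/2},n^{7/3}\}$.

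(b) Take $k=c+1$ and $\kappa=1/(2^k-1)$.

(c) For $\alpha\ge2$, use the known combinatorial $(2,1)$-approximation. For $\alpha<2$, take an integer $k>\beta/(4-2\alpha)$ and $\kappa=1/(2^k-1)$. If the guarantee applies only beyond a constant distance, also choose $2k$ larger than that distance.

(d) Take $k=3$ and $\kappa=1/7$. This is valid because $\frac32\cdot6+\frac52<12$. ∎

## 7. What remains open

Our lower bounds do not apply to algorithms that use fast matrix multiplication, and Theorem 1 shows that parts (c) and (d) of Corollary 4 fail for them. We do not know whether such algorithms can go below stretch $3/2$ with constant additive error in almost quadratic time.

For combinatorial algorithms, the exponent for additive error 2 is now determined under the clique hypothesis. For additive error 4 it lies between $15/7$ and $11/5$. We do not settle whether a $(2,0)$-approximation can be computed in almost quadratic time combinatorially, or in weighted graphs.
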